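\documentclass{amsart}
\usepackage{amssymb,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\MUR}{MU_{\mathbb{R}}}
\newcommand{\MW}{\mathit{MW}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\bc}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\tr}{tr}

\title{String orientations at every chromatic height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a tower of $E_\infty$ Thom spectra $\MW_n$ of real vector bundles, whose first three terms lie over $MSO$, $MSpin$ and $MString$. We show that $\MW_n$ admits an $E_\infty$-map to every higher real $K$-theory of height $n$, and that at the prime $2$ it has the Bousfield class of $BP\bc{n}$. This tower therefore has the properties that Ravenel and Hovey predicted for the spectra $MO\bc{m}$, and which Hui and Luecke recently showed those spectra lack. The proof studies maps from Real bordism to a spectrum of units by means of the chromatic filtration.
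\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An oriented real vector bundle has a Thom class in integral cohomology. A spin structure gives a Thom class in real $K$-theory, and a string structure gives one in topological modular forms. These facts are recorded by maps of $E_\infty$-rings \cite{ABS, AHR}
\[MSO \to H\Z, \qquad MSpin \to KO, \qquad MString \to TMF.\]
At the prime $2$ the targets have chromatic heights $0$, $1$ and $2$, and so do the sources. This paper continues the sequence to all heights.

The natural targets have been available for a long time. Let $E_n$ be the Lubin--Tate spectrum of the Honda formal group of height $n$ over $\F_{p^n}$. The extended Morava stabilizer group $\mathbb{G}_n$ acts on it through $E_\infty$-maps \cite{GH04}.

\begin{defn}
A \emph{higher real $K$-theory} of height $n$ is an $E_\infty$-ring $E_n^{hG}$ with $G \leq \mathbb{G}_n$ finite. The \emph{chromatic support} of a spectrum $X$ is the set of integers $i \geq 0$ with $K(i)_* X \neq 0$.
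\end{defn}

Hovey \cite{Hov97} asked for bordism spectra that map to the higher real $K$-theories. The obvious candidates are the Thom spectra $MO\bc{m}$ of the connective covers of $BO$. Write $\phi(r) = 2, 4, 8, 9, \ldots$ for the degree of the $r$-th nonzero homotopy group of $BSO$.

\begin{conj}[Ravenel, Hovey {\cite[Conj.~2.1.2(1),(3)]{Hov97}}]
\label{conj:RH}
At the prime $2$, the spectrum $MO\bc{\phi(n+1)}$ has chromatic support $\{0, \ldots, n\}$ and admits a ring map to $E_n$.
\end{conj}

Hovey and Ravenel proved that the support is no larger than this \cite{HR95}. However, the conjecture has just been disproved.

\begin{thm}[Hui--Luecke {\cite[Thm.~A]{HL26}}]
At the prime $2$, the chromatic support of $MO\bc{m}$ is $\{0,1,2\}$ for every $m \geq 8$.
\end{thm}

So no amount of connectivity produces an orientation at height $3$ or above, and the problem behind the conjecture is left without a candidate: which structure on a real vector bundle does at height $n$ what a string structure does at height $2$? Our answer is to filter $KO$ by Real bordism in place of connectivity. Let $\MUR$ be the Real bordism spectrum and $\rho$ the real regular representation of $C_2$.

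\begin{defn}
For $k \geq 1$, put $X_k := (\Sigma^{k\rho} \MUR)^{C_2}$ and $\tilde{X}_k := \tau_{\geq k+1} X_k$. The Real orientation of Atiyah's Real $K$-theory gives a map $f_k: X_k \to bo$. For $n \geq 0$, we let $\MW_n$ be the $E_\infty$ Thom spectrum of $\Omega^\infty \tilde{X}_{n+1} \to BO$.
\end{defn}

The space $\Omega^\infty X_k$ is the fixed locus of a Real Wilson space \cite{HH18}. Its lowest homotopy group is $\Z/2$ in degree $k$, and $\tilde{X}_k$ is the fiber of the corresponding class $w: X_k \to \Sigma^k H\F_2$. Thus $\MW_n$ is the bordism theory of manifolds $M$ with a lift of the stable normal bundle to $\MUR^{(n+1)\rho}(M)$ and a trivialization of the resulting class in $H^{n+1}(M;\F_2)$. No prime and no Lubin--Tate theory enters this definition. These spectra form a tower, and $\MW_0$, $\MW_1$, $\MW_2$ map to $MSO$, $MSpin$, $MString$ respectively.

\begin{thm}
\label{thm:main}
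Let $n \geq 1$.
\begin{enumerate}[(a)]
\item For every prime $p$ and every finite subgroup $G \leq \mathbb{G}_n$, there is a map of $E_\infty$-rings \[\MW_n \to E_n^{hG}.\]
\item At the prime $2$, the spectrum $\MW_n$ has chromatic support $\{0, \ldots, n\}$. More precisely, it has the same Bousfield class as $BP\bc{n}$.
\item At the prime $2$, the map $X_{n+1} \to bo \to bgl_1 E_n^{hG}$ given by the $J$-homomorphism factors as
\[X_{n+1} \xrightarrow{w} \Sigma^{n+1} H\F_2 \xrightarrow{\Sigma\omega} bgl_1 E_n^{hG},\]
where $\omega$ is a primitive square root of unity of height $n$.
\end{enumerate}
\end{thm}

Parts (a) and (b) say that both assertions of conjecture \ref{conj:RH} become true when $MO\bc{\phi(n+1)}$ is replaced by $\MW_n$. Moreover the ring map can be taken to be $E_\infty$ and to land in any higher real $K$-theory. Part (c) generalizes the way in which $w_1$ twists integral cohomology and $w_2$ twists real $K$-theory. Twists by Eilenberg--Mac~Lane spaces at higher heights were studied in \cite{SW15}, and higher roots of unity in \cite{CSY24}.

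Here is a consequence that does not mention $\MW_n$. For a CW complex $B$, let $I(B) \subset KO^0(B)$ be the ideal of virtual bundles of rank zero.

\begin{cor}
\label{cor:ideal}
Every element of $I(B)^{n+2}$ is orientable for every higher real $K$-theory of height $n$. At the prime $2$ the exponent cannot be lowered: the product $(L_1 - 1) \cdots (L_{n+1} - 1)$ of tautological classes over $(\mathbb{R}P^\infty)^{n+1}$ is not orientable for $E_n$.
\end{cor}

Let us mention the closest earlier results beyond height $2$.
\begin{enumerate}[(1)]
\item The idea of using Wilson spaces in place of connective covers is due to Hovey and Ravenel \cite{HR95}. Answering their question, Chatham \cite{Cha22} constructed a unital map from the Thom spectrum of a complex Wilson space to $E_{p-1}^{hC_p}$ for odd $p$.
\item Burklund, Schlank and Yuan \cite{BSY22} constructed $E_\infty$-maps from $MU$ to Lubin--Tate theories over algebraically closed fields. No ring that maps to $MU$ has bounded chromatic support, so complex bundles cannot give a theory with property (b).
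\item Kitchloo and Wilson \cite{KW15} showed that $2^{n+1}$ times a real bundle is orientable for Real Johnson--Wilson theory of height $n$. For a real line bundle $L$ we have $(L-1)^{n+2} = \pm 2^{n+1}(L-1)$, so corollary \ref{cor:ideal} gives the same bound for line bundles and every $G$.
\end{enumerate}

\subsection*{Outline}
In section \ref{sec:structures} we describe the spectra $X_k$ and the bundles that lift to them.

In section \ref{sec:units} we study the units of $E_n$. Following Ando, Hopkins and Rezk \cite{AHR}, we compare $gl_1 E_n$ with $E_n$ through their common underlying space. The outcome is theorem \ref{thm:ct}: for $m > n$, the $G$-module $[\Sigma^{2m} MU, gl_1 E_n]$ has no Tate cohomology.

In section \ref{sec:orientation} we combine this with the Real evenness of $E_n$, due to Hahn and Shi, to show that the group containing the obstruction to an orientation vanishes (theorem \ref{thm:vanishing}).

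In section \ref{sec:height} we bound the height of $\MW_n$ using Milnor primitives and prove parts (b) and (c). An appendix recalls the finite complexes used there.

\subsection*{Conventions}
We write $\hom$ for mapping spectra and $\Omega^\infty_0$ for the identity component of $\Omega^\infty$. A spectrum is $t$-connective if $\pi_i = 0$ for $i < t$, and $t$-truncated if $\pi_i = 0$ for $i > t$.

\section{Tangential structures from Real bordism}
\label{sec:structures}

\subsection{The tower}
We use the following standard facts \cite{Ara79, HK01}. The genuine $C_2$-spectrum $\MUR$ is a ring spectrum with underlying spectrum $MU$ and geometric fixed points $MO$. Schubert cells give it a filtration whose quotients are finite wedges of spheres $S^{j\rho}$ with $j \geq 0$. Real $K$-theory $KR$ has fixed points $KO$, its transfer is realification, and it has an invertible Bott class $\beta \in \pi_\rho^{C_2} KR$. There is a ring map $\theta: \MUR \to KR$ that takes the Real orientation to $\beta^{-1}(L-1)$.

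Passing to fixed points in $\beta^k \theta: \Sigma^{k\rho} \MUR \to KR$ gives a map $X_k \to KO$. By part (a) below it lifts uniquely to $bo = \tau_{\geq 1} KO$, and this lift is $f_k$.

\begin{prop}
\label{prop:Xk}
Let $k \geq 1$.
\begin{enumerate}[(a)]
\item The spectrum $X_k$ is $k$-connective and of finite type, and $\pi_k X_k \cong \Z/2$.
\item There is a cofiber sequence
\[(\Sigma^{k\rho} \MUR)_{hC_2} \to \tilde{X}_k \to \bigvee_\alpha \Sigma^{m_\alpha} H\F_2\]
in which every $m_\alpha$ is at least $k+2$.
\item There is a map $X_{k+1} \to \tilde{X}_k$ over $bo$.
\end{enumerate}
\end{prop}
\begin{proof}
Isotropy separation gives a cofiber sequence
\[(\Sigma^{k\rho} \MUR)_{hC_2} \to X_k \to \Sigma^k MO.\]
The first term is $2k$-connective and of finite type. This proves (a), and shows that $w$ is the composite $X_k \to \Sigma^k MO \to \Sigma^k H\F_2$. Taking fibers over $\Sigma^k H\F_2$ gives (b), because $MO$ is a wedge of suspensions of $H\F_2$ and $\pi_1 MO = 0$.

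The coefficient of $xy$ in the formal group law of $\MUR$ is a class in $\pi_\rho^{C_2} \MUR$ which $\theta$ takes to $\beta$. Multiplication by it gives a map $X_{k+1} \to X_k$ over $bo$. This lifts to $\tilde{X}_k$ since $X_{k+1}$ is $(k+1)$-connective.
\end{proof}

\begin{rem}
Part (c) gives $E_\infty$-maps $\MW_{n+1} \to \MW_n$. By (b), the spectra $\tilde{X}_1$, $\tilde{X}_2$, $\tilde{X}_3$ are $2$-, $4$- and $5$-connective respectively. Their maps to $bo$ therefore lift to $bso$, $bspin$ and $bstring$.
\end{rem}

\subsection{Products of bundles}
If $B$ is given the trivial action, then $[B, \Omega^\infty X_k] = \MUR^{k\rho}(B)$.

\begin{prop}
\label{prop:products}
Let $V_1, \ldots, V_k \in I(B)$. Then $V_1 \cdots V_k$ lifts to a map $B \to \Omega^\infty X_k$, along which $w$ pulls back to $w_1(V_1) \cdots w_1(V_k)$.
\end{prop}
\begin{proof}
Give $BU$ the conjugation action, whose fixed locus is $BO$, and consider the first Real Chern class $c_1 \in \MUR^\rho(BU)$. The class $\beta\theta(c_1) \in KR^0(BU)$ is the tautological one. Indeed, by the splitting principle it suffices to check this over $(\mathbb{C}P^\infty)^q$, where both classes equal $\sum (L_i - 1)$. Restricting to $BO$, we see that $c_1$ is a section of $\Omega^\infty f_1$. In particular $f_1$ is an isomorphism on $\pi_1$, so $w = f_1^* w_1$ on $X_1$.

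This settles the case $k = 1$. In general we take the lift $c_1(V_1) \cdots c_1(V_k)$, and use that $\theta$, passage to geometric fixed points, and $MO \to H\F_2$ are multiplicative.
\end{proof}

\section{The chromatic filtration of \texorpdfstring{$gl_1 E_n$}{gl1 En}}
\label{sec:units}

Fix a prime $p$, a height $n \geq 1$ and a finite subgroup $G \leq \mathbb{G}_n$. Write $E = E_n$ and $\g := \tau_{\geq 1} gl_1 E$. The spectrum $\g$ is $p$-local and its homotopy lies in even degrees. Subtracting $1$ gives a $\mathbb{G}_n$-equivariant equivalence of pointed spaces
\begin{equation}
\label{eqn:shift}
\Omega^\infty \g \simeq \Omega^\infty_0 E.
\end{equation}

Let $L_r^f$ be the finite localization of $p$-local spectra, that is, localization at $T(0) \vee \cdots \vee T(r)$, where $T(0) = H\mathbb{Q}$ and $T(i)$ is a $v_i$-telescope. It is smashing. Let $C_r X$ be the fiber of $X \to L_r^f X$, put $C_{-1} X = X$, and define $M_r X$ by the cofiber sequence
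\[C_r X \to C_{r-1} X \to M_r X.\]
We need three known facts.
\begin{enumerate}[(F1)]
\item There is a tower of connective generalized Moore spectra $V_j = S^0/(p^{a_0}, \ldots, v_r^{a_r})$, of type $r+1$, with $C_r X \simeq \colim_j \hom(V_j, X)$ \cite[\S 4, \S 7]{HS99}.
\item For $r \geq 1$, the Bousfield--Kuhn functor $\Phi_r$ from pointed spaces to spectra satisfies $\Phi_r \Omega^\infty \simeq L_{T(r)}$, and $M_r X \to M_r L_{T(r)} X$ is an equivalence \cite{Bou01, Kuh08}.
\item The reduced $T(i)$-homology of $K(\Z/p, m)$ vanishes for $m > i$ \cite[Thm.~E]{CSY22}.
\end{enumerate}

The sequence $p, v_1, \ldots, v_{n-1}$ is regular in $E_*$ and $v_n$ is a unit. So (F1) shows that, for $0 \leq r \leq n$, the groups $\pi_* C_r E$ lie in degrees congruent to $r+1$ modulo $2$, and that $C_n E \simeq 0$.

\subsection{What the underlying space remembers}
We first transfer this parity statement from $E$ to $\g$. The two lemmas below are a form of Bousfield's comparison of stable and unstable localizations \cite{Bou01}. We include proofs because the exact range matters. Call a pointed space $U$ \emph{$r$-acyclic} if $L_r^f \Sigma^\infty U \simeq 0$.

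\begin{lem}
\label{lem:acyclic}
Let $r \geq 0$, and let $Z$ be an $(r+1)$-connective $p$-local spectrum with $L_r^f Z \simeq 0$. Then $\Omega^\infty Z$ is $r$-acyclic.
\end{lem}
\begin{proof}
Let $\mathcal{C}$ be the class of $1$-connective $p$-local spectra whose zeroth space is $r$-acyclic. The functor $L_r^f \Sigma^\infty_+ \Omega^\infty$ from connective spectra to $L_r^f$-local $E_\infty$-rings preserves colimits, and $\mathcal{C}$ consists of the objects sent to the initial ring. So $\mathcal{C}$ is closed under colimits and extensions. By (F3) it contains $\Sigma^m HA$ whenever $m > r$ and $A$ is a $p$-torsion group.

Let $V$ be the suspension spectrum of an $r$-connected finite complex of type $r+1$. By the Snaith splitting, $V \in \mathcal{C}$. The $t$-structure generated by $V$ \cite[Prop.~1.4.4.11]{HA} gives a cofiber sequence $Z' \to Z \to Z''$, where $Z'$ is built from $V$ by colimits and extensions and $\Map(V, Z'') \simeq *$. Thus $Z' \in \mathcal{C}$. The spectrum $Z''$ is $(r+1)$-connective and $L_r^f$-acyclic, so its homotopy groups are $p$-torsion. It suffices to show that $Z''$ is bounded above, for then $Z'' \in \mathcal{C}$.

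Let $d$ be the dimension of the bottom cell of $V$. Then $\Sigma^d H\F_p$ is a retract of $V \wedge H\F_p$, so $\Map(\Sigma^d H\F_p, Z'') \simeq *$. Since the spectra $V_j$ of (F1) are connective, it follows that
\[\Map(\Sigma^d H\F_p, \hom(V_j, Z'')) \simeq *.\]
Now $\hom(V, Z'')$ is bounded above, so $\hom(V_j, Z'')$ is bounded above by the thick subcategory theorem \cite{HS98}. Its homotopy groups are $p$-torsion. If its top nonzero homotopy group lies in degree $q$, then it receives a nonzero map from $\Sigma^q H\F_p$, and so $q < d$. Hence $Z'' \simeq \colim_j \hom(V_j, Z'')$ is $(d-1)$-truncated.
\end{proof}

\begin{lem}
\label{lem:space}
Let $X$ be a $p$-local spectrum and $r \geq 0$. For $i > r$, the group $\pi_i C_r X$ depends only on the pointed homotopy type of $\Omega^\infty_0 X$.
\end{lem}
\begin{proof}
The spectrum $\tau_{\leq r} C_r X$ is bounded above and has torsion homotopy groups, so it is $L_r^f$-acyclic. Hence so is $\tau_{> r} C_r X$. By lemma \ref{lem:acyclic}, the space $U_X := \Omega^\infty \tau_{> r} C_r X$ is $r$-connected and $r$-acyclic. For any $r$-connected and $r$-acyclic pointed space $U$ we have
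\[[U, U_X]_* \cong [\Sigma^\infty U, C_r X] \cong [\Sigma^\infty U, X] \cong [U, \Omega^\infty_0 X]_*.\]
By the Yoneda lemma in the homotopy category of such spaces, $\Omega^\infty_0 X$ determines $U_X$.
\end{proof}

Applying this to \eqref{eqn:shift}, we obtain:

\begin{prop}
\label{prop:parity}
For $0 \leq r \leq n$, we have $\pi_i C_r \g = 0$ whenever $i > r$ and $i \equiv r \pmod 2$. Moreover, $C_n \g$ is $n$-truncated.
\end{prop}

\begin{rem}
The last assertion is a version of the theorem of Ando, Hopkins and Rezk on the discrepancy spectrum \cite[Thm.~4.11]{AHR}.
\end{rem}

\subsection{The monochromatic layers}
Call a $G$-module \emph{cohomologically trivial} if all of its Tate cohomology groups $\hat{H}^*(G;-)$ vanish. In all that follows, $G$ acts trivially on $MU$.

\begin{lem}
\label{lem:trace}
The ring $\Lambda := \pi_0(E \wedge MU)$ contains an element $b$ with $\sum_{\gamma \in G} \gamma(b) = 1$.
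\end{lem}
\begin{proof}
The image of the trace is an ideal of $\Lambda^G$, and $\Lambda$ is integral over $\Lambda^G$. So it suffices to show that $\varphi \circ \tr \neq 0$ for every surjection $\varphi: \Lambda \to K$ onto a field. Let $H = \{\gamma \in G \mid \varphi\gamma = \varphi\}$. Then $\varphi \circ \tr$ is $|H|$ times a sum of distinct ring maps $\Lambda \to K$, and these are linearly independent. Since $\Lambda$ is $p$-local, we need only rule out that $K$ has characteristic $p$ and $H$ contains an element $\gamma$ of order $p$.

Suppose this happens. Choose a unit $u \in \pi_2 E$, let $x$ be the complex orientation of $MU$, and put $t = ux$. Then $(E \wedge MU)^0(\mathbb{C}P^\infty) = \Lambda[[t]]$, and $\gamma(t) = \lambda t$ with $\lambda = \gamma(u)/u$. From $\gamma^p = 1$ we get $\lambda \, \gamma(\lambda) \cdots \gamma^{p-1}(\lambda) = 1$. So $\varphi(\lambda)^p = 1$, and hence $\varphi(\lambda) = 1$. The composite
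\[E_0[[y]] = E^0(\mathbb{C}P^\infty) \to \Lambda[[t]] \xrightarrow{\varphi} K[[t]]\]
is therefore unchanged by precomposition with $\gamma$. It takes the coordinate $y$ to a coordinate, so its kernel is $\mathfrak{p}[[y]]$ for a proper ideal $\mathfrak{p}$ of the local ring $E_0$. It follows that $\gamma$ acts trivially on the quotient $\F_{p^n}[[y]]$ of $E_0[[y]]$. But $\mathbb{G}_n$ acts faithfully on this ring of functions on the Honda formal group, which is a contradiction.
\end{proof}

\begin{prop}
\label{prop:layers}
For $0 \leq r \leq n$, every homotopy group of $\hom(MU, M_r \g)$ is cohomologically trivial.
\end{prop}
\begin{proof}
For $r = 0$ these groups are rational. For $r \geq 1$, applying (F2) to \eqref{eqn:shift} gives a $G$-equivariant equivalence $M_r \g \simeq M_r E = M_r S^0 \wedge E$. Each group $N = \pi_i \hom(MU, M_r E)$ is a $\Lambda$-module on which $G$ acts semilinearly. By lemma \ref{lem:trace}, the identity of $N$ is the trace of the additive endomorphism given by multiplication by $b$. So $N$ is a retract of an induced module.
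\end{proof}

\subsection{Maps from complex bordism}
We can now assemble the layers.

\begin{thm}
\label{thm:ct}
If $m \geq n+1$, then the $G$-module $[\Sigma^{2m} MU, \g]$ is cohomologically trivial.
\end{thm}
\begin{proof}
We begin with a remark. If a spectrum $Z$ has $\pi_{i+2j} Z = 0$ for all $j \geq 0$, then $\pi_i \hom(MU, Z) = 0$. Indeed, $MU$ has cells in nonnegative even dimensions, so the statement holds for each skeleton. The restriction maps between skeleta are surjective on $\pi_{i+1}$, so there is no $\lim^1$ term.

Put $P_r = \hom(MU, C_r \g)$. By this remark and proposition \ref{prop:parity}, we have $\pi_i P_r = 0$ when $i > r$ and $i \equiv r \pmod 2$. This also holds for $r = -1$, because $\g$ has even homotopy. In addition, $P_n$ is $n$-truncated. For $0 \leq r \leq n$, consider the exact sequence
\[\pi_{2m-r} P_r \to \pi_{2m-r} P_{r-1} \to \pi_{2m-r} \hom(MU, M_r \g) \to \pi_{2m-r-1} P_r \to \pi_{2m-r-1} P_{r-1}.\]
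Both outer terms vanish, since $m > r$. Writing $N_r := \pi_{2m-r} P_{r-1}$, we get short exact sequences of $G$-modules
\[0 \to N_r \to \pi_{2m-r} \hom(MU, M_r \g) \to N_{r+1} \to 0.\]
The middle terms are cohomologically trivial by proposition \ref{prop:layers}. Finally $N_{n+1} = \pi_{2m-n-1} P_n = 0$, because $2m - n - 1 > n$. By descending induction, $N_0 = [\Sigma^{2m} MU, \g]$ is cohomologically trivial.
\end{proof}

\section{The orientation}
\label{sec:orientation}

We keep the notation of section \ref{sec:units}. The formal inverse $-1 \in \mathbb{G}_n$ is central, so adjoining it to $G$ gives another finite group. In this section we let $C_2$ act on $E$ and $\g$ through $-1$, and we write $[-,-]^{C_2}$ for homotopy classes of maps of Borel $C_2$-spectra.

\subsection{Real evenness}
The input from Real homotopy theory is the following.

\begin{thm}[Hahn--Shi {\cite[\S 6]{HS20}}]
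\label{thm:HS}
For every $j$, we have $[S^{j\rho-1}, E]^{C_2} = 0$, and the restriction $[S^{j\rho}, E]^{C_2} \to \pi_{2j} E$ is an isomorphism.
\end{thm}

Hahn and Shi work at $p = 2$. For odd $p$ the statement is immediate, because $2$ is invertible and $-1$ acts on $\pi_{2j} E$ by $(-1)^j$.

\begin{prop}
\label{prop:realeven}
Let $m \geq 2$ and $Y = \Sigma^{m\rho} \MUR$. Then $[Y, \Sigma\g]^{C_2} = 0$, and the restriction $[Y, \g]^{C_2} \to [\Sigma^{2m} MU, \g]$ is an isomorphism.
\end{prop}
\begin{proof}
For $j \geq 2$, the spheres $S^{j\rho}$ and $S^{j\rho-1}$ are connected pointed $C_2$-spaces. So by \eqref{eqn:shift}, theorem \ref{thm:HS} holds for these $j$ with $\g$ in place of $E$.

The spectrum $Y$ is the colimit of finite stages whose successive quotients are finite wedges of spheres $S^{j\rho}$ with $j \geq m$. By induction, $[Y', \Sigma\g]^{C_2} = 0$ for each stage $Y'$. If $Y' \subset Y''$ are successive stages with quotient $T$, then there is an exact sequence
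\[[\Sigma Y', \g]^{C_2} \xrightarrow{\partial} [T, \g]^{C_2} \to [Y'', \g]^{C_2} \to [Y', \g]^{C_2} \to 0.\]
In the underlying sequence the first group is zero for parity reasons. Since restriction is injective on $[T, \g]^{C_2}$, it follows that $\partial = 0$. By induction and the five lemma, restriction is an isomorphism for each stage.

We have also shown that the towers $[Y', \g]^{C_2}$ and $[\Sigma Y', \g]^{C_2}$ have surjective transition maps. So there are no $\lim^1$ terms, and both claims pass to $Y$.
\end{proof}

\subsection{Descent}
The next lemma uses the slice tower of an even $C_2$-spectrum, as in Hill--Meier \cite{HM17}. We construct the part we need directly. Truncations of genuine $C_2$-spectra refer to the standard $t$-structure, and $\upi$ denotes homotopy Mackey functors.

\begin{lem}
\label{lem:descent}
Let $N$ be a genuine $C_2$-spectrum with an action of $G$. Suppose that, for every $t \geq 0$,
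\begin{enumerate}[(i)]
\item $\upi_{t\rho-1} N = 0$, and
\item both values of $\upi_{t\rho} N$ are cohomologically trivial $G$-modules.
\end{enumerate}
Then $\pi_{-1} (N^{C_2})^{hG} = 0$.
\end{lem}
\begin{proof}
Write $\rho = 1 + \sigma$. The cofiber sequence $C_{2+} \to S^0 \to S^\sigma$ shows that $\Sigma^{-\sigma}$ preserves $0$-truncated objects and takes connective objects to $(-1)$-connective ones.

Suppose that $N'$ satisfies $\upi_{\rho-1} N' = 0$. In the cofiber sequence
\[\Sigma^{-\rho} \tau_{\geq 1} N' \to \Sigma^{-\rho} N' \to \Sigma^{-\rho} \tau_{\leq 0} N',\]
the first term is $(-1)$-connective and the last is $(-1)$-truncated. So $\upi_{-1}$ of the first term injects into $\upi_{\rho-1} N' = 0$. Hence the first term is the connective cover of the second, that is, $\tau_{\geq 1} N' \simeq \Sigma^\rho \tau_{\geq 0} \Sigma^{-\rho} N'$.

Apply this to $N' = \Sigma^{-t\rho} N$ for each $t \geq 0$. The spectra $F^t := \Sigma^{t\rho} \tau_{\geq 0} \Sigma^{-t\rho} N$ then form a $G$-equivariant tower
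\[\cdots \to F^2 \to F^1 \to F^0 = \tau_{\geq 0} N, \qquad F^t/F^{t+1} \simeq \Sigma^{t\rho} H\upi_{t\rho} N.\]
The sphere $S^{t\rho}$ has one fixed cell of dimension $t$ and free cells of dimensions $t+1, \ldots, 2t$. So $(F^t/F^{t+1})^{C_2}$ has a finite $G$-equivariant filtration with quotients $\Sigma^i HA$, where $i \geq t$ and $A$ is a value of $\upi_{t\rho} N$. By (ii), $(\Sigma^i HA)^{hG} \simeq \Sigma^i H(A^G)$. Therefore $((F^t/F^{t+1})^{C_2})^{hG}$ is connective.

Since $(F^t)^{C_2}$ is $t$-connective, we have
\[(\tau_{\geq 0} N^{C_2})^{hG} \simeq \lim_t \, ((F^0/F^t)^{C_2})^{hG}.\]
This is a tower of connective spectra whose transition maps are surjective on $\pi_0$, so its limit is connective. On the other hand, $\tau_{<0} N^{C_2}$ is $(-2)$-truncated by (i) with $t = 0$, and so are its homotopy fixed points. The lemma follows.
\end{proof}

\subsection{Vanishing of the obstruction group}

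\begin{thm}
\label{thm:vanishing}
If $G$ contains $-1$, then $[\tilde{X}_{n+1}, bgl_1 E^{hG}] = 0$.
\end{thm}
\begin{proof}
We have $gl_1 E^{hG} \simeq \tau_{\geq 0} (gl_1 E)^{hG}$, and the cofiber of $\g^{hG} \to (gl_1 E)^{hG}$ is $0$-truncated. Since $\tilde{X}_{n+1}$ is $3$-connective, the group in question is $[\tilde{X}_{n+1}, \Sigma \g^{hG}]$. We treat the two ends of the cofiber sequence in proposition \ref{prop:Xk}(b) separately.

The spectrum $H\F_2$ is $L_n^f$-acyclic, so $\hom(H\F_2, \g) \simeq \hom(H\F_2, C_n \g)$. This is $n$-truncated by proposition \ref{prop:parity}, and so are its homotopy fixed points. Hence $[\Sigma^m H\F_2, \Sigma \g^{hG}] = 0$ for $m \geq n+2$, which disposes of the wedge.

Now put $Y = \Sigma^{(n+1)\rho} \MUR$. The group $G \times C_2$ acts on $\hom(Y, \g)$, with $G$ acting on $\g$ and $C_2 = \{1, c\}$ acting on $Y$, and
\[[Y_{hC_2}, \Sigma \g^{hG}] = \pi_{-1} \hom(Y, \g)^{h(G \times C_2)}.\]
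Let $D$ be the central subgroup generated by $(-1, c)$, so that $G \times C_2 = G \times D$. Let $N$ be the cofree genuine $D$-spectrum on $\hom(Y, \g)$. It carries an action of $G$, and the group above is $\pi_{-1} (N^D)^{hG}$.

Let $t \geq 0$ and $m = n+1+t$. Proposition \ref{prop:realeven} shows that $\upi_{t\rho-1} N = 0$, and that both values of $\upi_{t\rho} N$ are isomorphic to the $G$-module $[\Sigma^{2m} MU, \g]$. This module is cohomologically trivial by theorem \ref{thm:ct}. So lemma \ref{lem:descent} applies, and the group vanishes.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}(a)]
If $G \leq G'$, there is an $E_\infty$-map $E^{hG'} \to E^{hG}$, so we may assume that $G$ contains $-1$. By the universal property of Thom spectra \cite{ABGHR}, an $E_\infty$-map $\MW_n \to E^{hG}$ is the same as a nullhomotopy of
\[\tilde{X}_{n+1} \to bo \xrightarrow{J} bgl_1 S^0 \to bgl_1 E^{hG}.\]
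One exists by theorem \ref{thm:vanishing}.
\end{proof}

\section{The chromatic height of \texorpdfstring{$\MW_n$}{MWn}}
\label{sec:height}

From now on $p = 2$, all spectra are $2$-local, and cohomology has coefficients in $\F_2$. Let $\A$ be the Steenrod algebra and $\A(N)$ the subalgebra generated by $Sq^1, \ldots, Sq^{2^N}$. Let $P^s_t$ be the Milnor basis element dual to $\xi_t^{2^s}$, and put $Q_i = P^0_{i+1}$. We write $U$ for Thom classes.

\subsection{Milnor primitives}
As in \cite{HR95}, the upper bound on the height comes from the action of $Q_i$ on the Thom class.

\begin{lem}
\label{lem:Qi}
For the bundle $(L_1 - 1) \cdots (L_k - 1)$ over $(\mathbb{R}P^\infty)^k$, we have $Q_i U \neq 0$ if and only if $i \geq k-1$.
\end{lem}
\begin{proof}
Put $x_a = w_1(L_a)$. The operation $Q_i$ is a derivation, and it multiplies the Thom class of a line bundle $L$ by $w_1(L)^{2^{i+1}-1}$. Our bundle is a signed sum of the line bundles $\bigotimes_{a \in S} L_a$ over all subsets $S \subseteq \{1, \ldots, k\}$. So $Q_i$ multiplies its Thom class by
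\[\sum_S \Bigl(\sum_{a \in S} x_a\Bigr)^{1 + 2 + \cdots + 2^i} = \sum_S \ \sum_{f: \{0, \ldots, i\} \to S} \ \prod_{j=0}^i x_{f(j)}^{2^j}.\]
A function $f$ occurs once for each $S$ containing its image, so only the surjections onto $\{1, \ldots, k\}$ survive modulo $2$. Distinct functions give distinct monomials, and surjections exist exactly when $i + 1 \geq k$.
\end{proof}

\begin{lem}
\label{lem:free}
Let $C$ be a connected $\A$-module coalgebra of finite type, with bottom class $U$.
\begin{enumerate}[(a)]
\item If $Q_i U \neq 0$, then $C$ is free over the exterior algebra on $Q_i$.
\item If $Q_i U \neq 0$ for all $i > n$, and $V$ is a finite $\A$-module that is free over $\A(2n)$, then $C \otimes V$ is free over $\A$.
\end{enumerate}
\end{lem}
\begin{proof}
For $s < t$, let $\mathcal{D}_{s,t} \subset \A$ be the sub-Hopf algebra dual to $\F_2[\xi_t]/(\xi_t^{2^{s+1}})$. It contains $P^s_t$, and its primitives are spanned by $Q_{t-1}$. If $Q_{t-1} U \neq 0$, then the coalgebra map $\mathcal{D}_{s,t} \to C$ given by acting on $U$ is injective on primitives, and hence injective. So $C$ is free over $\mathcal{D}_{s,t}$ by Milnor--Moore \cite[3.9, 4.4]{MM65}. The case $s = 0$ is (a).

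By Adams--Margolis \cite{AM71}, a bounded below $\A$-module is free if and only if its $P^s_t$-homology vanishes for all $s < t$. If $t \geq n+2$, then $C \otimes V$ is free over $\mathcal{D}_{s,t}$. If $t \leq n+1$, then $P^s_t$ lies in $\A(s+t-1) \subseteq \A(2n)$, over which $C \otimes V$ is free. In both cases the $P^s_t$-homology vanishes.
\end{proof}

Let $MX_k$ denote the Thom spectrum of $\Omega^\infty X_k \to BO$.

\begin{prop}
\label{prop:support}
Let $i \geq 1$.
\begin{enumerate}[(a)]
\item If $i \geq k-1$, then $Q_i U \neq 0$ in $H^* MX_k$, and $K(i)_* MX_k = 0$.
\item If $i > n$, then $Q_i U \neq 0$ in $H^* \MW_n$.
\item The chromatic support of $\MW_n$ is $\{0, \ldots, n\}$.
\end{enumerate}
\end{prop}
\begin{proof}
The first claim of (a) follows from proposition \ref{prop:products} and lemma \ref{lem:Qi}. By lemma \ref{lem:free}(a), the module $H^*(k(i) \wedge MX_k)$ is then free over $\A$. So $k(i) \wedge MX_k$ is a wedge of suspensions of $H\F_2$, and is $K(i)$-acyclic. Since $K(i)_* k(i) \neq 0$, the K\"unneth formula gives $K(i)_* MX_k = 0$.

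Proposition \ref{prop:Xk}(c) gives a ring map $MX_{n+2} \to \MW_n$ that respects Thom classes. This proves (b), and shows that $K(i)_* \MW_n = 0$ for $i > n$. For $0 \leq j \leq n$ the ring $K(j)_* E_n$ is nonzero, and it receives a ring map from $K(j)_* \MW_n$ by theorem \ref{thm:main}(a).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:ideal}]
The classes in $KO^0(B)$ that lift to $X_{n+2}$ form a subgroup, which contains $I(B)^{n+2}$ by proposition \ref{prop:products}. They lift further to $\tilde{X}_{n+1}$ by proposition \ref{prop:Xk}(c), so they are orientable by theorem \ref{thm:main}(a).

At the prime $2$, an $E_n$-orientation gives a $K(n)$-orientation. The class $U$ is then a permanent cycle in the Atiyah--Hirzebruch spectral sequence for $K(n)$, whose first differential is $v_n Q_n$. For the product of $n+1$ tautological classes this contradicts lemma \ref{lem:Qi}.
\end{proof}

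\subsection{The twist by a higher root of unity}
Following Carmeli, Schlank and Yanovski \cite{CSY24}, a \emph{square root of unity of height $n$} in a $K(n)$-local $E_\infty$-ring $R$ is a map $\omega: \Sigma^n H\F_2 \to gl_1 R$. It is \emph{primitive} if it remains essential in every nonzero $K(n)$-local $E_\infty$-$R$-algebra.

\begin{proof}[Proof of theorem \ref{thm:main}(c)]
Let $R = E_n^{hG}$. By part (a), the map $X_{n+1} \to bgl_1 R$ is null on the fiber $\tilde{X}_{n+1}$ of $w$. So it factors as $\Sigma\omega \circ w$ for some $\omega$. Suppose that $\omega$ becomes null in a $K(n)$-local $E_\infty$-$R$-algebra $R'$. Then there is a ring map $MX_{n+1} \to R'$. Its source is $K(n)$-acyclic by proposition \ref{prop:support}(a), so $R' \simeq 0$.
\end{proof}

\begin{rem}
Together with proposition \ref{prop:products}, this identifies the twist of $E_n^{hG}$-cohomology by a product $V_1 \cdots V_{n+1}$ of rank zero bundles. It is the composite
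\[B \xrightarrow{\ w_1(V_1) \cdots w_1(V_{n+1})\ } K(\Z/2, n+1) \xrightarrow{\ \Omega^\infty \Sigma\omega\ } BGL_1 E_n^{hG}.\]
\end{rem}

\subsection{The Bousfield class}
We adapt the method that Hovey used for $MO\bc{m}$ and $MU\bc{m}$ \cite{Hov97}. Let $\mathcal{P}$ be the quotient of $\A$ by the two-sided ideal generated by $Sq^1$. It is isomorphic to $\A$ with doubled degrees, it acts on the cohomology of any spectrum with even cells, and $H^* BP \cong \mathcal{P}$. Let $\mathcal{P}(N)$ correspond to $\A(N)$. By proposition \ref{prop:Smith}, there are nonzero finite spectra $F$ and $F'$ such that $H^* F$ is free over $\A(2n)$, while $F'$ has even cells and $H^* F'$ is free over $\mathcal{P}(2n)$.

\begin{lem}
\label{lem:BP}
$\bc{\MW_n} \leq \bc{BP}$.
\end{lem}
\begin{proof}
Put $k = n+1$ and $Z = (\mathbb{C}P^\infty)^{\wedge k}$. The product of the complex orientations gives a map
\[\Sigma^\infty Z \to \Sigma^{2k} MU \to (\Sigma^{k\rho} \MUR)_{hC_2} \to \tilde{X}_k.\]
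Since the transfer of $KR$ is realification, this classifies the real bundle underlying the product $(L_1 - 1) \cdots (L_k - 1)$ of complex line bundles. Extend it to a loop map $\Omega\Sigma Z \to \Omega^\infty \tilde{X}_k$, and let $M'$ be the Thom spectrum of the latter. Then $M'$ is a ring spectrum of finite type with even cells, and there is a ring map $M' \to \MW_n$.

The $\mathcal{P}$-algebra $H^* \mathbb{C}P^\infty$ is the double of the $\A$-algebra $H^* \mathbb{R}P^\infty$. So lemma \ref{lem:Qi} shows that the double of $Q_i$ is nonzero on the Thom class of $M'$ for $i \geq n$. By lemma \ref{lem:free}(b), $H^*(M' \wedge F')$ is free over $\mathcal{P}$. Since $M' \wedge F'$ has even cells, the elements of a basis lift to $BP$-cohomology, and they define an equivalence from $M' \wedge F'$ to a wedge of suspensions of $BP$.

The spectrum $F'$ has type $0$, so $\bc{F'} = \bc{S^0}$ \cite{HS98}. Therefore $\bc{\MW_n} \leq \bc{M'} = \bc{M' \wedge F'} = \bc{BP}$.
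\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}(b)]
We found the support in proposition \ref{prop:support}. By \cite[Thm.~2.1]{Rav84},
\[\bc{BP\bc{n}} = \bc{K(0)} \vee \cdots \vee \bc{K(n)} \vee \bc{H\F_2}.\]
Each of these theories is a field with nonzero homology on $\MW_n$. Hence $\bc{\MW_n} \geq \bc{BP\bc{n}}$.

For the converse, let $m$ be the type of $F$. By \cite{Rav84, HS98},
\[\bc{S^0} = \bc{T(0)} \vee \cdots \vee \bc{T(m-1)} \vee \bc{F}.\]
We smash each term with $\MW_n$.
\begin{itemize}
\item For $i \leq n$, lemma \ref{lem:BP} gives $\bc{\MW_n \wedge T(i)} \leq \bc{BP \wedge T(i)} = \bc{K(i)}$; for the equality see \cite{Hov95}.
\item For $i > n$ we have $\MW_n \wedge T(i) \simeq 0$, because a $K(i)$-acyclic ring spectrum is $T(i)$-acyclic \cite[Lem.~2.3]{LMMT}.
\item By proposition \ref{prop:support}(b) and lemma \ref{lem:free}(b), $H^*(\MW_n \wedge F)$ is free over $\A$. So $\MW_n \wedge F$ is a wedge of suspensions of $H\F_2$.
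\end{itemize}
Hence $\bc{\MW_n} \leq \bc{BP\bc{n}}$.
\end{proof}

Our argument proves that orientations exist, but it does not single one out. The classical orientations suggest two questions.

\begin{quest}
Which genera $\pi_* \MW_n \to \pi_* E_n^{hG} \otimes \mathbb{Q}$ come from $E_\infty$-maps? Is there a preferred one, playing the role of the $\hat{A}$-genus or the Witten genus?
\end{quest}

\begin{quest}
For a maximal finite subgroup $G$, how large is the image of $\pi_* \MW_n$ in $\pi_* E_n^{hG}$?
\end{quest}

\section{Appendix: Finite complexes with free cohomology}

The following is due to Mitchell \cite{Mit85} and J.~Smith. We recall how both cases follow from Smith's idempotents.

\begin{prop}
\label{prop:Smith}
For every $N$ there are nonzero finite $2$-local spectra $F$ and $F'$ such that $H^* F$ is free over $\A(N)$, $F'$ has even cells, and $H^* F'$ is free over $\mathcal{P}(N)$.
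\end{prop}
\begin{proof}
Smith's theorem \cite[App.~C]{Rav92} provides, for each $d \geq 1$, an integer $\ell$ and an idempotent $e \in \Z_{(2)}[\Sigma_\ell]$ with the following property: for an $\F_2$-vector space $W$, we have $e W^{\otimes \ell} \neq 0$ if and only if $\dim W \geq d$.

The algebra $\A$ acts freely on $x_1 \cdots x_q \in H^*((\mathbb{R}P^\infty)^q)$ in degrees up to $q$. So for $q$ large, a suitable finite skeleton $K$ of this space has a free $\A(N)$-submodule $V' \neq 0$ in $V = \tilde{H}^* K$. Since $\A(N)$ is self-injective, $V = V' \oplus V''$ as an $\A(N)$-module. Take $d = \dim V$, and let $F$ be the summand of $\Sigma^\infty K^{\wedge \ell}$ with cohomology $e V^{\otimes \ell} \neq 0$.

The module $V^{\otimes \ell}$ is the $\Sigma_\ell$-equivariant direct sum of $(V'')^{\otimes \ell}$ and a free $\A(N)$-module, and $e$ annihilates the first summand. So $H^* F$ is a summand of a free module, and hence is free. Using $\mathbb{C}P^\infty$ in place of $\mathbb{R}P^\infty$ gives $F'$.
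\end{proof}

\begin{thebibliography}{ABGHR}

\bibitem[ABGHR]{ABGHR} M.~Ando, A.~J. Blumberg, D.~Gepner, M.~J. Hopkins and C.~Rezk, \emph{Units of ring spectra, orientations, and Thom spectra via rigid infinite loop space theory}, J. Topol. \textbf{7} (2014).

\bibitem[ABS64]{ABS} M.~F. Atiyah, R.~Bott and A.~Shapiro, \emph{Clifford modules}, Topology \textbf{3} (1964), suppl.~1.

\bibitem[AHR10]{AHR} M.~Ando, M.~J. Hopkins and C.~Rezk, \emph{Multiplicative orientations of $KO$-theory and of the spectrum of topological modular forms}, preprint, 2010.

\bibitem[AM71]{AM71} J.~F. Adams and H.~R. Margolis, \emph{Modules over the Steenrod algebra}, Topology \textbf{10} (1971).

\bibitem[Ara79]{Ara79} S.~Araki, \emph{Orientations in $\tau$-cohomology theories}, Japan. J. Math. \textbf{5} (1979).

\bibitem[Bou01]{Bou01} A.~K. Bousfield, \emph{On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. \textbf{353} (2001).

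\bibitem[BSY22]{BSY22} R.~Burklund, T.~M. Schlank and A.~Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.

\bibitem[Cha22]{Cha22} H.~Chatham, \emph{An orientation map for height $p-1$ real $E$-theory}, Proc. Amer. Math. Soc. \textbf{150} (2022).

\bibitem[CSY22]{CSY22} S.~Carmeli, T.~M. Schlank and L.~Yanovski, \emph{Ambidexterity in chromatic homotopy theory}, Invent. Math. \textbf{228} (2022).

\bibitem[CSY24]{CSY24} S.~Carmeli, T.~M. Schlank and L.~Yanovski, \emph{Chromatic cyclotomic extensions}, Geom. Topol. \textbf{28} (2024).

\bibitem[GH04]{GH04} P.~G. Goerss and M.~J. Hopkins, \emph{Moduli spaces of commutative ring spectra}, in Structured ring spectra, London Math. Soc. Lecture Note Ser. 315, 2004.

\bibitem[HH18]{HH18} M.~A. Hill and M.~J. Hopkins, \emph{Real Wilson spaces I}, arXiv:1806.11033.

\bibitem[HK01]{HK01} P.~Hu and I.~Kriz, \emph{Real-oriented homotopy theory and an analogue of the Adams--Novikov spectral sequence}, Topology \textbf{40} (2001).

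\bibitem[HL26]{HL26} L.~Hui and K.~Luecke, \emph{Structured Picard elements}, arXiv:2612.18681.

\bibitem[HM17]{HM17} M.~A. Hill and L.~Meier, \emph{The $C_2$-spectrum $\mathrm{Tmf}_1(3)$ and its Anderson dual}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem[Hov95]{Hov95} M.~Hovey, \emph{Bousfield localization functors and Hopkins' chromatic splitting conjecture}, Contemp. Math. \textbf{181} (1995).

\bibitem[Hov97]{Hov97} M.~Hovey, \emph{$v_n$-elements in ring spectra and applications to bordism theory}, Duke Math. J. \textbf{88} (1997).

\bibitem[HR95]{HR95} M.~Hovey and D.~C. Ravenel, \emph{The $7$-connected cobordism ring at $p = 3$}, Trans. Amer. Math. Soc. \textbf{347} (1995).

\bibitem[HS98]{HS98} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. \textbf{148} (1998).

\bibitem[HS99]{HS99} M.~Hovey and N.~P. Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. \textbf{139} (1999).

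\bibitem[HS20]{HS20} J.~Hahn and X.~D. Shi, \emph{Real orientations of Lubin--Tate spectra}, Invent. Math. \textbf{221} (2020).

\bibitem[Kuh08]{Kuh08} N.~J. Kuhn, \emph{A guide to telescopic functors}, Homology Homotopy Appl. \textbf{10} (2008).

\bibitem[KW15]{KW15} N.~Kitchloo and W.~S. Wilson, \emph{The $ER(n)$-cohomology of $BO(q)$ and real Johnson--Wilson orientations for vector bundles}, Bull. Lond. Math. Soc. \textbf{47} (2015).

\bibitem[LMMT24]{LMMT} M.~Land, A.~Mathew, L.~Meier and G.~Tamme, \emph{Purity in chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mit85]{Mit85} S.~A. Mitchell, \emph{Finite complexes with $A(n)$-free cohomology}, Topology \textbf{24} (1985).

\bibitem[MM65]{MM65} J.~W. Milnor and J.~C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. \textbf{81} (1965).

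\bibitem[Rav84]{Rav84} D.~C. Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer. J. Math. \textbf{106} (1984).

\bibitem[Rav92]{Rav92} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Stud. 128, 1992.

\bibitem[SW15]{SW15} H.~Sati and C.~Westerland, \emph{Twisted Morava $K$-theory and $E$-theory}, J. Topol. \textbf{8} (2015).

\end{thebibliography}

\end{document}
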